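\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{paralist}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\iin}{\mathrm{in}}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Noetherianity up to symmetry for arbitrary permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the permutation groups for which Hilbert's basis theorem holds up to symmetry. If a group $G$ permutes the variables of a polynomial ring over a field, then the $G$-invariant ideals satisfy the ascending chain condition if and only if divisibility up to $G$ is a well-quasi-order on the monomials. It even suffices to consider monomials with exponents at most two. The known sufficient conditions also require an ordering of the variables that is adapted to the action, and we prove that such an ordering always exists. For group actions, this settles a problem of Ghosh, Lasota and Lopez. We deduce that Pouzet's conjecture on labelled well-quasi-orders holds for homogeneous structures of any arity, and that invariant ideals have finitely many initial ideals with respect to compatible term orders.
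\end{abstract}

\maketitle

\section{Introduction}

Hilbert's basis theorem fails in infinitely many variables, but it can remain true for ideals that are invariant under a large group of permutations of the variables. For the full symmetric group this goes back to Cohen \cite{Co}, and it was rediscovered and extended in \cite{AH,HS}. The proofs have two ingredients: a well-quasi-order on the monomials, and a term order that is respected by sufficiently many symmetries. The first ingredient is indispensable, as one sees from monomial ideals. It is therefore natural to ask whether the second one is a real restriction.

Let $G$ be a group of permutations of a non-empty set $X$, let $\KK$ be a commutative Noetherian ring, and let $c\in\NN$. We write $[c]:=\{1,\dots,c\}$ and consider
\[
R:=\KK[x_{i,v}\mid i\in[c],\,v\in X]
\]
with the action $g\cdot x_{i,v}:=x_{i,gv}$. For finite $S\subseteq X$, let $R_S$ be the subring in the variables with $v\in S$. We call $R$ \emph{$G$-Noetherian} if every ascending chain of $G$-invariant ideals becomes stationary. A monomial $u$ \emph{$G$-divides} a monomial $u'$ if $g\cdot u$ divides $u'$ for some $g\in G$.

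An infinite sequence in a quasi-ordered set is \emph{bad} if no term is less than or equal to a later one, and a \emph{well-quasi-order} (wqo) is a quasi-order without bad sequences. For a wqo $Q$, a \emph{$Q$-labelled set} is a pair $(S,\lambda)$ with $S\subseteq X$ finite and $\lambda:S\to Q$. Given a linear order $<$ on $X$, we write $(S,\lambda)\sqsubseteq(S',\lambda')$ if there is $g\in G$ such that
\[
gS\subseteq S',\qquad g\text{ is increasing on }S,\qquad \lambda(v)\leq\lambda'(gv)\text{ for all }v\in S.
\]
We call $<$ \emph{admissible} if $\sqsubseteq$ is a wqo for every wqo $Q$. The order need not be $G$-invariant. For example, Higman's lemma says that the usual order on $\NN$ is admissible for the symmetric group. Our main result reads as follows.

\begin{theorem}\label{main}
For every permutation group $G$ on $X$, these conditions are equivalent:
\begin{compactenum}[(1)]
\item For $c=1$, $G$-divisibility is a wqo on the monomials all of whose exponents are at most $2$.
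\item For $c=1$ and some field $\KK$, the ring $R$ is $G$-Noetherian.
\item For every $c$ and every commutative Noetherian ring $\KK$, the ring $R$ is $G$-Noetherian.
\item There is an admissible linear order on $X$.
\end{compactenum}
\end{theorem}

The closest earlier result is due to Ghosh and Lasota \cite{GLa}. They showed that a wqo condition on labelled sets is necessary for Noetherianity up to symmetry, and that such a condition is sufficient if the action preserves a linear order. Whether the order can be dispensed with was left open there and, for group actions, by Ghosh and Lopez \cite{GLo}. Theorem \ref{main} answers this for all groups. It also shows that $G$-Noetherianity depends neither on the field nor on $c$. The setting of \cite{GLa} includes monoids of self-embeddings of non-homogeneous structures, which we do not treat.

The new implication is (1) $\Rightarrow$ (4). An arbitrary order on $X$ is in general not admissible (see Remark \ref{rem}), so an order has to be constructed from (1) alone. Our first step resembles Lindner's proof \cite{Li} that the stability indices of the initial chains of an invariant ideal chain are bounded independently of the term order. She shows that otherwise new generators would be needed on larger and larger sets of variables, and that these generators would form a bad sequence. We apply a bad-sequence argument to a different kind of minimal object, namely to the obstructions to cutting a set of variables into two parts that interact only weakly. The existence of such a cut can then be checked on subsets of bounded size. From this we obtain a tree-like decomposition of every finite subset of $X$, and we order its points as the leaves of the tree.

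The theorem has two further consequences. Corollary \ref{pouzet} proves Pouzet's conjecture \cite{Po}, which predicts that well-quasi-ordering with two labels implies well-quasi-ordering with any finite number of labels, for the finite substructures of any homogeneous relational structure. For classes of graphs, the approach to this conjecture through clique-width was proposed in \cite{DRT} and pursued in \cite{DL,DMT}. We follow the same overall plan, but we allow arbitrary arities and use no results from these papers. Theorem \ref{initial} carries Lindner's finiteness theorem for initial ideals over to all groups satisfying (1).

Section \ref{prep} contains the bounded-size principle and its consequences for cuts and trees. In Section \ref{width} we construct decompositions of bounded width. Section \ref{proof} combines these results to prove Theorem \ref{main} and derives the two consequences.

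\section{Technical preparations}\label{prep}

Throughout this section and the next, $G$ satisfies condition (1) of Theorem \ref{main}. All bounds may depend on $G$. For $B\subseteq X$, let $G_B$ be the pointwise stabilizer of $B$. Where a set is expected, a tuple stands for the set of its entries. We use freely that every sequence in a wqo has an infinite ascending subsequence, and that finite unions and products of wqos are wqos.

The hypothesis on $G$ will enter only through the following lemma.

\begin{lemma}\label{local}
Let $m\geq0$. Then $G$ has finitely many orbits on $X^m$. Moreover, let $P$ be a $G$-invariant set of pairs $(a,S)$ with $a\in X^m$ and $S\subseteq X$ finite. Then there is $N$ such that for every $(a,S)\in P$, some $S_0\subseteq S$ with $|S_0|<N$ satisfies $(a,S_0)\in P$.
\end{lemma}
\begin{proof}
We claim that for every sequence of pairs $(a_n,S_n)$ there are $i<j$ and $g\in G$ with $ga_i=a_j$ and $gS_i\subseteq S_j$. We may assume that the number of distinct entries of $a_n$, and the set of positions whose entry lies in $S_n$, do not depend on $n$. Let $u_n$ be the monomial with exponent $2$ at the entries of $a_n$ and exponent $1$ at the other points of $S_n$. After passing to a subsequence, there are $g_n\in G$ such that $g_n\cdot u_n$ divides $u_{n+1}$. Then $g_n$ maps the set of entries of $a_n$ onto that of $a_{n+1}$, and hence maps the other points of $S_n$ into $S_{n+1}$. Put $h_n:=g_{n-1}\cdots g_1$. The tuples $h_n^{-1}a_n$ have their entries among those of $a_1$, so $h_i^{-1}a_i=h_j^{-1}a_j$ for some $i<j$. Now $g:=h_jh_i^{-1}$ proves the claim.

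Taking $S_n=\emptyset$ gives the first assertion. If the second one failed, there would be pairs $(a_n,S_n)\in P$ with $|S_1|<|S_2|<\cdots$ and $S_n$ minimal under inclusion for the given $a_n$. The claim would yield $(a_j,gS_i)\in P$ with $gS_i\subsetneq S_j$, contradicting minimality.
\end{proof}

Two tuples $a,a'$ have the same \emph{type over} $B\subseteq X$, written $a\equiv_Ba'$, if they lie in the same $G_{B_0}$-orbit for every finite $B_0\subseteq B$.

Let $B$ be finite. As $G_B$ has finitely many orbits on $X^2$, there is a finest $G_B$-invariant equivalence relation $\approx_B$ on $X$ with finitely many classes. Its classes are the \emph{strong types over} $B$, and their number is bounded in terms of $|B|$. The relation $\approx_B$ refines $\equiv_B$ and becomes finer as $B$ grows. Every subset of $X$ with a finite $G_B$-orbit is a union of strong types over $B$.

\begin{lemma}\label{arity}
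There is $k\geq2$ with the following properties.
\begin{compactenum}[(1)]
\item Two tuples of equal length lie in the same $G$-orbit if all their corresponding subtuples of length at most $k$ do.
\item If $B$ is finite and $y\not\approx_By'$, then $y\not\approx_{B_0}y'$ for some $B_0\subseteq B$ with $|B_0|\leq k$.
\end{compactenum}
\end{lemma}
\begin{proof}
Apply Lemma \ref{local} to the conditions $y\not\equiv_Sy'$ and $y\not\approx_Sy'$ on $((y,y'),S)$, and let $k\geq2$ be at least as large as both resulting numbers. This gives (2). For (1), induction on the length allows us to assume that the tuples are $(a,y)$ and $(a,y')$. By hypothesis, $y$ and $y'$ have the same type over any $k-1$ or fewer entries of $a$. Hence $y\equiv_ay'$.
\end{proof}

We fix this $k$. A shorter non-empty tuple is regarded as a $k$-tuple by repeating its last entry. By part (1), the relation $a\equiv_Ba'$ can be tested on subtuples of length at most $k$, and against tuples of length at most $k$ from $B$. We refer to the latter as \emph{test tuples}.

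Let $S\subseteq X$ be finite. For $Y\subseteq Z\subseteq S$, put
\[
\rho(Y,Z):=\text{number of types of tuples in }Y^k\text{ over }S\sm Z,\qquad\rho(Z):=\rho(Z,Z).
\]
This way of measuring cuts is the one behind Blumensath's partition width \cite{Bl}. We call $Y$ \emph{full in} $Z$ if $\rho(Y,Z)=\rho(Z)$. In that case the part of a $k$-tuple lying in $Z$ can be replaced by a tuple from $Y$ of the same type over $S\sm Z$. Every $Z$ has a full subset with at most $k\rho(Z)$ elements.

\begin{lemma}\label{basic}
The number $\rho(S\sm Z)$ is bounded in terms of $\rho(Z)$. If $Z,Z'\subseteq S$ are disjoint, then the type of $a\in(Z\cup Z')^k$ over $S\sm(Z\cup Z')$ is determined by the set of positions with entries in $Z$, the type of the $Z$-part of $a$ over $S\sm Z$, and the type of its $Z'$-part over $S\sm Z'$. In particular, $\rho(Z\cup Z')$ is bounded in terms of $\rho(Z)$ and $\rho(Z')$.
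\end{lemma}
\begin{proof}
The type of $b\in(S\sm Z)^k$ over $Z$ is determined by the orbits of $b$ and of the tuples $(a,b)$, where $a$ runs through representatives of the $\rho(Z)$ types in $Z^k$. For the second statement, exchange the two parts one after the other.
\end{proof}

The next proposition turns cuts that exist on all small subsets into a cut of the whole set. It will be used twice, and both halves of our argument depend on it.

\begin{proposition}\label{cut}
For every $r$ there is $N\geq1$ with the following property. Let $S$ be finite, $j\leq r$ and $Z_0\subseteq\dots\subseteq Z_N\subseteq S$, where $\rho(Z_0),\rho(Z_N)\leq r$ and $\rho(Z_i,Z_{i+1})\leq j$ for all $i<N$. Then there is $Z$ with $Z_0\subseteq Z\subseteq Z_N$ and $\rho(Z)\leq j$.
\end{proposition}
\begin{proof}
Choose $C$ full in $Z_0$ and $C'$ full in $S\sm Z_N$, both of size bounded in terms of $r$. Call a finite set $F$ \emph{separable} if there is $F'\subseteq F$ such that $(C\cup F')^k$ has at most $j$ types over $C'\cup(F\sm F')$. Non-separability is a $G$-invariant condition on $F$ together with tuples listing $C$ and $C'$. There are boundedly many possibilities for $j$, $|C|$ and $|C'|$. So Lemma \ref{local} provides $N$, depending only on $r$, such that every non-separable set has a non-separable subset with fewer than $N$ elements.

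Put $M:=Z_N\sm Z_0$. A subset $F\subseteq M$ with $|F|<N$ misses one of the sets $Z_{i+1}\sm Z_i$, and then $F':=F\cap Z_i$ shows that $F$ is separable. Hence $M$ is separable, say by $M'$. Let $Z:=Z_0\cup M'$.

As $C$ is full in $Z_0$, every tuple in $Z^k$ has the same type over $S\sm Z$ as a tuple in $(C\cup M')^k$. Two tuples of the latter kind with the same type over $C'\cup(M\sm M')$ have the same type over $S\sm Z$, because the part of a test tuple lying in $S\sm Z_N$ can be replaced by a tuple from $C'$. Thus $\rho(Z)\leq j$.
\end{proof}

A \emph{hierarchy} on a finite set $S\neq\emptyset$ is a family $\cL$ of non-empty subsets of $S$ such that $S\in\cL$, any two members are nested or disjoint, and every member with at least two elements is the disjoint union of two members. It is thus a binary tree whose leaves are the points of $S$. Its \emph{width} is $\max_{W\in\cL}\rho(W)$.

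The following proof adapts the exchange argument for linked decompositions from \cite{Th,GGW}. Full subsets take the place of the submodularity used there.

\begin{proposition}\label{linked}
Let $r$ and $N$ be as in Proposition \ref{cut}. If $S$ has a hierarchy of width at most $r$, then it has one, say $\cL$, with the following additional property. Whenever $W_0\subseteq\dots\subseteq W_N$ in $\cL$ satisfy $\rho(W_i,W_{i'})=j$ for all $i<i'$, there is $W\in\cL$ with $W_0\subseteq W\subseteq W_N$ and $\rho(W)=j$.
\end{proposition}
\begin{proof}
The \emph{value} of a pair $W\subseteq W'$ of members of a hierarchy is the minimum of $\rho(V)$ over all members $V$ with $W\subseteq V\subseteq W'$. Let $n_i$ be the number of pairs of value $i$. Among the hierarchies of width at most $r$, choose $\cL$ with $(n_r,\dots,n_1)$ lexicographically minimal.

Suppose the property fails, and put $Y:=W_0$, $Y':=W_N$. Every set $Z$ with $Y\subseteq Z\subseteq Y'$ satisfies
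\[
j\leq\rho(Y,Z)\leq\rho(Z)\qquad\text{and}\qquad j\leq\rho(Z,Y')\leq\rho(Z).
\]
So $(Y,Y')$ has value greater than $j$, while Proposition \ref{cut} gives such a set $Z$ with $\rho(Z)=j$. Say that $Z$ \emph{splits} $W$ if $W\cap Z$ and $W\sm Z$ are non-empty. Choose $Z$ so that it splits as few members of $\cL$ disjoint from $Y$ as possible. The displayed inequalities are equalities for $Z$, which means:
\begin{compactenum}[(a)]
\item $Y$ is full in $Z$;
\item tuples from $Z$ with the same type over $S\sm Y'$ have the same type over $S\sm Z$.
\end{compactenum}

For $W\in\cL$, put $W^-:=W\cap Z$. Put $W^+:=W\cup Z$ if $Y\subseteq W$, and $W^+:=W\sm Z$ otherwise. Both operations preserve inclusion and disjointness. The non-empty sets $W^-$ form a hierarchy on $Z$, and the non-empty sets $W^+$ form a hierarchy on $S$ with $Z$ contracted to a point. Together they form a hierarchy $\cL'$ on $S$. We claim that for all $W\in\cL$,
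\begin{equation}\label{claim}
\rho(W^\pm)\leq\max(\rho(W),j),\quad\text{and if both }\rho(W^\pm)>j,\text{ then both }\rho(W^\pm)<\rho(W).
\end{equation}
If $W\subseteq Y$, $W\supseteq Y'$ or $W\cap Y'=\emptyset$, then one of $W^\pm$ is $W$ and the other one is $Z$ or empty, so (\ref{claim}) holds. We may therefore assume that $W\subseteq Y'$ and that $W$ either contains $Y$ or is disjoint from it.

Let $a,a'$ be tuples from $W\cap Z$ with the same type over $S\sm W$. For every tuple $z$ from $Z\sm W$, the tuples $(a,z)$ and $(a',z)$ have the same type over $S\sm Y'$, hence over $S\sm Z$ by (b). So $a$ and $a'$ have the same type over $S\sm(W\cap Z)$, which shows $\rho(W^-)=\rho(W^-,W)\leq\rho(W)$. If equality holds, then $W\cap Z$ is full in $W$. Every tuple in $(W\cup Z)^k$ then has the type of a tuple in $Z^k$ over $S\sm(W\cup Z)$. Hence
\begin{equation}\label{eqcase}
\rho(W^-)=\rho(W)\ \Rightarrow\ \rho(W\cup Z)\leq j.
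\end{equation}

Assume $Y\subseteq W$. By (a), we have $\rho(W^+)=\rho(W,W\cup Z)\leq\rho(W)$. If equality holds, then the type of a tuple from $W$ over $S\sm(W\cup Z)$ determines its type over $S\sm W$. This gives $\rho(W^-)=\rho(W^-,W)\leq\rho(Z)=j$. Together with (\ref{eqcase}), we obtain (\ref{claim}).

Now assume $Y\cap W=\emptyset$. By (a), we can replace the $Z$-part of a test tuple by a tuple from $Y$, which shows $\rho(W^+)=\rho(W^+,W)\leq\rho(W)$. If equality holds, then $W\sm Z$ is full in $W$. Replacing the $W$-part of a test tuple by a tuple from $W\sm Z$ then gives $\rho(Z\sm W)\leq\rho(Z)=j$. If both $\rho(W^\pm)$ exceed $j$, then $Z$ splits $W$. In this case $Z\cup W$ and $Z\sm W$ lie between $Y$ and $Y'$ and split fewer members disjoint from $Y$ than $Z$ does. By the choice of $Z$, both have $\rho>j$, so neither equality can hold. This proves (\ref{claim}). In particular, $\cL'$ has width at most $r$.

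Let $U\subseteq U'$ be a pair in $\cL'$ of value greater than $j$. As $Z$ does not lie between $U$ and $U'$, there are a sign $\varepsilon$ and a pair $W\subseteq W'$ in $\cL$ with $U=W^\varepsilon$ and $U'=(W')^\varepsilon$. Assign $(U,U')$ to one such pair. Every $V\in\cL$ between $W$ and $W'$ has $V^\varepsilon$ between $U$ and $U'$. So by (\ref{claim}), the value of $(U,U')$ is at most that of $(W,W')$. A pair of $\cL$ receives at most one new pair for each sign, and if it receives two, then both have strictly smaller value. The pair $(Y,Y')$ receives none, because $Y^+=Z=(Y')^-$.

Let $i>j$ be the largest value of a pair of $\cL$ that does not receive a pair of the same value. Passing from $\cL$ to $\cL'$ decreases $n_i$ and preserves $n_{i'}$ for $i'>i$. This contradicts the choice of $\cL$.
\end{proof}

We will encode these hierarchies by trees of the following kind. Fix $r,N\geq1$ and a wqo $Q$. Consider finite rooted trees in which every node has at most one left and at most one right child. Every node $v$ carries a label in $Q$ and a \emph{size} $n(v)\in[r]$, and for every child $v$ of a node $w$, a map $[n(v)]\to[n(w)]$ is given. If $v$ lies below $w$, where $v=w$ is allowed, let $\varphi_{v,w}$ be the composite map along the path. Its \emph{rank} is the cardinality of its image. A \emph{$(j,h)$-chain} is a sequence of distinct nodes $v_0,\dots,v_h$, each below the next, such that $\varphi_{v_i,v_{i'}}$ has rank $j$ for all $i<i'$. We speak of a \emph{$Q$-tree} if the following holds:
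\begin{compactenum}[(T1)]
\item Every bijective map $\varphi_{v,w}$ is the identity.
\item For every $(j,N)$-chain, some node on the path from $v_0$ to $v_N$ has size $j$.
\end{compactenum}

An \emph{embedding} of $Q$-trees is a map $\iota$ on the nodes that preserves sizes, weakly increases labels and satisfies two conditions:
\begin{compactitem}
\item The path from the image of the root to the root of the target carries the identity map.
\item A node $v$ has a child $v_1$ on a given side if and only if $\iota(v)$ has a child $w_1$ on that side. In this case $\varphi_{v_1,v}=\varphi_{w_1,\iota(v)}$, the node $\iota(v_1)$ lies below $w_1$, and $\varphi_{\iota(v_1),w_1}$ is the identity.
\end{compactitem}
Embeddings preserve all maps $\varphi_{v,w}$ and can be composed. The next lemma is a relative of Friedman's gap version of Kruskal's theorem \cite{Si}.

\begin{lemma}\label{trees}
For every wqo $Q$, embeddability is a wqo on the $Q$-trees.
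\end{lemma}
\begin{proof}
Call a class of trees, defined without reference to labels, \emph{good} if it is a wqo for every $Q$. We will use the following pruning principle. If $\cA$ is a well-quasi-ordered set of $Q$-trees, then the $Q$-trees that become members of a given good class after deleting some subtrees belonging to $\cA$ form a wqo. To see this, record each deleted subtree, with its side and its edge map, in the label of its former parent. The new labels range over a wqo, and an embedding of the pruned trees extends to the original ones. Note that subtrees and pruned trees inherit (T1) and (T2).

Let $\cT_j$ be the class of trees in which all maps $\varphi_{v,w}$ have rank at least $j$. We show by descending induction that $\cT_j$ is good, starting with $\cT_{r+1}=\emptyset$. The case $j=1$ is the lemma.

Let $\cB_h$ consist of the trees in $\cT_j$ without a $(j,h)$-chain. A tree in $\cB_1$ has a single node or lies in $\cT_{j+1}$, so $\cB_1$ is good. In a tree from $\cB_{h+1}$, delete the subtrees at the highest non-root nodes whose map to the root has rank $j$. These subtrees lie in $\cB_h$, and the remaining tree lies in $\cB_1$. By pruning and induction, every $\cB_h$ is good. By (T2), a tree in $\cT_j$ without non-root nodes of size $j$ belongs to $\cB_{N+1}$.

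Let $\cS$ be the set of $Q$-trees in $\cT_j$ whose root has size $j$, and suppose that $\cS$ is not a wqo. Following Nash-Williams \cite{NW}, choose a bad sequence $t_1,t_2,\dots$ in $\cS$ in which each term has as few nodes as possible, given its predecessors. Let $\cA\subseteq\cS$ be the set of subtrees of the $t_n$ at non-root nodes of size $j$. In $\cT_j$, every map between nodes of size $j$ is bijective, hence the identity. So each of these subtrees embeds into the tree it comes from.

If $\cA$ had a bad sequence, it would have one of the form $s_1,s_2,\dots$ with $s_i$ coming from $t_{n_i}$ and $n_1\leq n_2\leq\cdots$. Then $t_1,\dots,t_{n_1-1},s_1,s_2,\dots$ would be bad, contradicting minimality. Thus $\cA$ is a wqo. Pruning the $t_n$ at their highest non-root nodes of size $j$ leaves trees in $\cB_{N+1}$, so $(t_n)$ is not bad after all. Hence $\cS$ is a wqo. The same pruning, with $\cS$ in place of $\cA$, shows that $\cT_j$ is good.
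\end{proof}

\section{Construction of hierarchies of bounded width}\label{width}

Our aim is to bound the width of a suitable hierarchy independently of $S$. We first show that a single point cannot carry both coordinates of a large grid. Excluding such grids is a familiar theme in the model theory of monadic dependence, see \cite{BS,BL}. Here it follows from Proposition \ref{cut}. The letters $\sigma$ and $\tau$ denote two-element sets of row and column indices, respectively.

\begin{lemma}\label{grid}
For all $\ell$ and $m\geq2$ there is $n$ with the following property. Let points $y_{\sigma,\tau}\in X$ and tuples $a_\sigma,b_\tau\in X^\ell$ be given for $\sigma,\tau\subseteq[n]$. Then there are $m$-element sets $I,J\subseteq[n]$ such that, for $\sigma$ ranging over the pairs in $I$ and $\tau$ over the pairs in $J$, one of these statements holds:
\begin{compactenum}[(i)]
\item All $a_\sigma$ have the same type over the set of all entries of the $y_{\sigma,\tau}$ and the $b_\tau$.
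\item All $b_\tau$ have the same type over the set of all entries of the $y_{\sigma,\tau}$ and the $a_\sigma$.
\end{compactenum}
\end{lemma}
\begin{proof}
The \emph{subarray} on $(I,J)$ consists of the $y_{\sigma,\tau}$, $a_\sigma$, $b_\tau$ with $\sigma\subseteq I$ and $\tau\subseteq J$. By the product version of Ramsey's theorem, we may assume that the $G$-orbit of this subarray, listed according to the order of the indices, depends only on $|I|$ and $|J|$. Indeed, by Lemma \ref{arity}(1) it suffices to achieve this for $|I|,|J|\leq2k$. We call this property \emph{uniformity}.

Choose $m_1$ large in terms of $\ell$ and $m$, then $m_2$ large in terms of $m_1$, and then $L$ large in terms of $m_2$. Take blocks $I_1<I_2<\cdots$ of rows and $J_1<J_2<\cdots$ of columns, each of size $m_2$, and consider the first $L$ \emph{windows} of the staircase
\[
(I_1,J_1),\ (I_1,J_2),\ (I_2,J_2),\ (I_2,J_3),\ \dots
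\]
Let $U_p$ be the set of entries of the subarrays on the first $p$ windows, and put $S:=U_L$. All rows and columns of the first $p$ windows precede those of the windows numbered $p+2$ or higher.

Suppose that some $y_{\sigma,\tau}$ of the last window lies in $U_{L-2}$. By uniformity, $y_{\sigma,\tau}$ is then the same point for all $\sigma,\tau$ avoiding the first two indices. Another application of uniformity gives (i). So we may assume that this does not happen.

By uniformity, the type of a $k$-tuple from $U_p$ over $S\sm U_{p+1}$ is determined by which coordinates of $y$, $a$, $b$ its entries are, and by the relative order of their indices. So $\rho(U_p,U_{p+1})\leq j$ for some $j$ depending only on $\ell$. The sizes of $U_1$ and $S\sm U_{L-2}$ are bounded in terms of $\ell$ and $m_2$. By Lemma \ref{basic}, so are $\rho(U_1)$ and $\rho(U_{L-2})$. For suitable $L$, Proposition \ref{cut} therefore gives $Z$ with $U_1\subseteq Z\subseteq U_{L-2}$ and $\rho(Z)\leq j$. Then $\rho(S\sm Z)$ is bounded in terms of $\ell$ as well.

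By Ramsey's theorem, we can shrink the blocks to size $m_1$ so that within each window, whether an entry lies in $Z$ depends only on which coordinate of $y$, $a$, $b$ it is. This takes two rounds, one for the odd and one for the even windows, so the required $m_2$ does not depend on $L$. The points $y_{\sigma,\tau}$ lie in $Z$ in the first window and outside $Z$ in the last one. Hence they change sides between two consecutive windows. We treat the case where these share their rows and derive (i). If they share their columns, the symmetric argument gives (ii).

So let the $y_{\sigma,\tau}$ lie in $Z$ on $(I,J)$ and outside $Z$ on $(I,J')$. Shrink $J$ and $J'$ to size $m$. Let $a'_\sigma$ and $a''_\sigma$ be the parts of $a_\sigma$ inside and outside $Z$. Let $b''$ list the entries outside $Z$ of the $b_\tau$ with $\tau\subseteq J$, and let $b'$ list the entries inside $Z$ of the $b_\tau$ with $\tau\subseteq J'$. The number of types of the tuples $(a''_\sigma,b'')$ over $Z$ is bounded in terms of $\ell$ and $m$, and so is the number of types of the tuples $(a'_\sigma,b')$ over $S\sm Z$. By the choice of $m_1$, we can shrink $I$ to size $m$ so that both types are independent of $\sigma$.

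Now all $a''_\sigma$ have the same type over the $a'_\sigma$ together with the $y$- and $b$-entries on $(I,J)$. Likewise, all $a'_\sigma$ have the same type over the $a''_\sigma$ together with the $y$- and $b$-entries on $(I,J')$. By uniformity, the latter statement also holds with $J$ in place of $J'$. Exchanging the two parts of $a_\sigma$ one after the other gives (i).
\end{proof}

We say that a tuple $a$ \emph{splits} a strong type $p$ over a finite set $A$ if $p$ meets more than one orbit of $G_{A\cup a}$. The non-empty intersections of $p$ with these orbits are then called \emph{fragments}.

\begin{lemma}\label{fragments}
For every $\ell$ there is $M(\ell)$ such that, for every finite $A$ and every $a\in X^\ell$, the strong types over $A$ that are split by $a$ have at most $M(\ell)$ fragments in total.
\end{lemma}
\begin{proof}
Choose $m\geq3$ such that $m-1$ exceeds the number of strong types over any set with at most $\ell+2k$ elements. Let $n$ be given by Lemma \ref{grid} for $m$ and tuples of length $\max(\ell,2k)$. Suppose there are $2n$ distinct fragments $\Gamma_t$.

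Let $H\leq G_A$ be the subgroup of finite index that fixes every strong type over $A$ setwise. No $\Gamma_t$ is a union of strong types over $A$, so its stabilizer has infinite index in $H$. By Neumann's lemma \cite{Ne}, a group is not a finite union of cosets of subgroups of infinite index. We can thus choose $h_1,h_2,\ldots\in H$ successively such that $h_s\Gamma_t\neq h_{s'}\Gamma_t$ for all $s\neq s'$ and all $t$.

By Ramsey's theorem, we can keep infinitely many indices $s$ and $n$ of the indices $t$ so that $h_s\Gamma_t\not\subseteq h_{s'}\Gamma_t$ holds for all remaining $t$, either whenever $s<s'$ or whenever $s>s'$. Reversing the order of the indices $s$ if necessary, we assume the former. For $\sigma=\{s<s'\}$, put $a_\sigma:=h_sa$ and choose $y_{\sigma,t}\in h_s\Gamma_t\sm h_{s'}\Gamma_t$.

The sets $h_s\Gamma_t$ and $h_{s'}\Gamma_t$ lie in the same strong type over $A$. Therefore $(y_{\sigma,t},h_sa)\not\equiv_A(y_{\sigma,t},h_{s'}a)$. For $t\neq t'$, the points $y_{\sigma,t}$ and $y_{\sigma,t'}$ lie in different strong types over $A$ or in different orbits of $G_{A\cup a_\sigma}$. By Lemma \ref{arity}, there are subsets $B_t,B_{t,t'}\subseteq A$ with at most $k$ elements such that
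\begin{equation}\label{detect}
(y_{\sigma,t},h_sa)\not\equiv_{B_t}(y_{\sigma,t},h_{s'}a)
\qquad\text{and}\qquad
y_{\sigma,t}\not\approx_{B_{t,t'}\cup a_\sigma}y_{\sigma,t'}.
\end{equation}
As $A$ is finite, Ramsey's theorem lets us keep $n$ indices $s$ for which these subsets do not depend on $\sigma$. For $\tau=\{t<t'\}$, put $y_{\sigma,\tau}:=y_{\sigma,t}$, and let $b_\tau$ be a $2k$-tuple containing $B_t\cup B_{t,t'}$. Apply Lemma \ref{grid}, after equalizing the lengths by repeating entries.

If (i) holds, take $s<s'<s''$ in $I$. Then $a_{\{s,s'\}}=h_sa$ and $a_{\{s',s''\}}=h_{s'}a$ contradict the first relation in (\ref{detect}) for $t=\min J$. If (ii) holds, fix $\sigma$ and $\tau$. The second relation then shows that the $m-1$ points $y_{\sigma,t}$ with $t\in J\sm\{\max J\}$ have pairwise distinct strong types over $a_\sigma\cup b_\tau$. This contradicts the choice of $m$.
\end{proof}

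\begin{lemma}\label{mult}
There is a number $\mu$ for which the following statements hold.
\begin{compactenum}[(1)]
\item For finite $B$, every orbit of $G_B$ on $X$ contains at most $\mu$ strong types over $B$.
\item For finite $B$ and $a\in X^\ell$, every such orbit contains at most $\mu+M(\ell)$ orbits of $G_{B\cup a}$.
\item If $P\subseteq X$ has at most $d$ types over an arbitrary set $B$, then the number of types of $P^k$ over $B$ is bounded in terms of $d$.
\end{compactenum}
\end{lemma}
\begin{proof}
Let $\kappa$ bound the number of strong types over sets with at most $k$ elements, and let $p$ be an orbit of $G_B$. Suppose that $A\subseteq B$ and that $\approx_A$ and $\approx_B$ differ on $p$. By Lemma \ref{arity}(2), there is $B_0\subseteq B$ with $|B_0|\leq k$ such that $\approx_{B_0}$ separates two points in one class of $\approx_A$ on $p$. The group $G_B$ preserves both relations and is transitive on $p$, so this happens in every class of $\approx_A$ on $p$.

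This has two consequences. First, $\approx_{A\cup B_0}$ has at least twice as many classes on $p$ as $\approx_A$. Second, let $a$ list $B_0$ and one point from each strong type over $B_0$. Then $\equiv_a$ refines $\approx_{B_0}$, so $a$ splits every strong type over $A$ that meets $p$. Hence $\approx_A$ has at most $M(k+\kappa)$ classes on $p$.

Start with $A=\emptyset$ and repeatedly replace $A$ by $A\cup B_0$. By these two observations, $\approx_A$ and $\approx_B$ agree on $p$ after boundedly many steps. At that point $|A|$ is bounded, which proves (1).

Statement (2) follows from (1) and Lemma \ref{fragments}. For finite $B$, we obtain (3) by applying (2) to one coordinate after the other. For infinite $B$, note that finitely many distinct types are already distinct over a finite subset of $B$.
\end{proof}

Let $A$ be finite. We call the finitely many orbits of $G_A$ on $X\sm A$ the \emph{cells over} $A$. Two disjoint unions of cells $P,P'$ are \emph{independent} if $P$ has finitely many types over $A\cup P'$. In this case the types in $P$ are unions of strong types over $A$, so each cell of $P$ has at most $\mu$ of them. Moreover, $P^k$ has finitely many types over $A\cup P'$ by Lemma \ref{mult}(3).

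Independence is symmetric. Indeed, the type of $y\in P'$ over $A\cup P$ is determined by the $G_A$-orbits of $y$ and of the tuples $(a,y)$, where $a$ runs through representatives of these finitely many types in $P^k$.

Call two distinct cells \emph{adjacent} if they are not independent. If a cell $p$ is not independent of $P'$, then $P'$ has infinitely many types over $A\cup p$, so $p$ is adjacent to some cell of $P'$. A \emph{component over} $A$ is the union of the cells in a connected component of the adjacency graph.

\begin{lemma}\label{components}
The number of cells in a component over $A$ is bounded independently of $A$.
\end{lemma}
\begin{proof}
We first bound the degrees in the adjacency graph. Let $p$ be adjacent to $q$. Then $p$ has infinitely many types over $A\cup q$, but only finitely many strong types over $A$. So some $a\in q^k$ splits a strong type contained in $p$. This property of $a$ depends only on its $G_A$-orbit. By Lemma \ref{mult}(3), the number of $G_A$-orbits on $q^k$ is bounded, and by Lemma \ref{fragments}, each of them accounts for at most $M(k)$ cells $p$. Thus all degrees are at most some $\Delta$ that does not depend on $A$.

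It now suffices to show that any two distinct neighbours $q,q'$ of a cell $p$ are adjacent, for then a component has at most $\Delta+1$ cells. Suppose that $q$ and $q'$ are independent. Choose a tuple $b$ from $q'$ such that $p$ contains more than $\mu\Delta$ cells over $A\cup b$. The set $q$ consists of at most $\mu$ cells over $A\cup b$. We will show that every cell $p_0\subseteq p$ over $A\cup b$ has infinitely many types over $A\cup q$. Each $p_0$ is then adjacent to one of the cells in $q$, which contradicts the degree bound over $A\cup b$.

The group $G_A$ acts on types over $A\cup q$. By independence, the type of $b$ has a finite orbit, so its stabilizer $H$ has finite index in $G_A$. Let $y\in p_0$ and $h\in H$. For every finite $F\subseteq q$ there is $g\in G_{A\cup F}$ with $ghb=b$, and then
\[
hy\equiv_{A\cup F}ghy\in p_0.
\]
If $p_0$ had only finitely many types over $A\cup q$, then $hy$ would have one of them, since $F$ is arbitrary. As $p$ is a finite union of $G_A$-translates of $Hy$, it would have finitely many types over $A\cup q$. This contradicts the adjacency of $p$ and $q$.
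\end{proof}

\begin{proposition}\label{bounded}
There is $r$ such that every finite non-empty $S\subseteq X$ has a hierarchy of width at most $r$.
\end{proposition}
\begin{proof}
Let $D$ be a component over a finite set $A$. Each of its boundedly many cells is independent of the union of the cells outside $D$, so it has at most $\mu$ types over $X\sm D$. By Lemma \ref{mult}(3), the number of types of $D^k$ over $X\sm D$ is bounded, and hence so is $\rho(S\cap D)$.

For $v\in D$, the set $D\sm\{v\}$ has finitely many types over $(X\sm D)\cup\{v\}$, because $k\geq2$. It is therefore a union of components over $A\cup\{v\}$. The number of these components is bounded by Lemmas \ref{mult}(2) and \ref{components}.

Partition $S$ by the components over $\emptyset$. Whenever a part $S\cap D$, with $D$ a component over $A$, has at least two elements, choose $v\in S\cap D$. Partition this part into $\{v\}$ and its non-empty intersections with the components over $A\cup\{v\}$. The process ends in singletons. Each step produces boundedly many parts, all with bounded $\rho$. Joining the parts of each step one at a time gives a hierarchy, and its width is bounded by Lemma \ref{basic}.
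\end{proof}

\section{Proof of Theorem \ref{main} and implications}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (3) $\Rightarrow$ (2) is trivial. For (2) $\Rightarrow$ (1), note that the orbits of the first $n$ terms of a bad sequence of monomials generate a strictly ascending chain of invariant ideals.

(1) $\Rightarrow$ (4). Take $r$ from Proposition \ref{bounded} and the corresponding $N$ from Proposition \ref{cut}. For every finite $S\neq\emptyset$, choose a hierarchy $\cL_S$ as in Proposition \ref{linked}. Designate a left and a right child for each of its inner nodes, and let $<_S$ be the left-to-right order of the leaves.

For $W\in\cL_S$, let $T_W$ be the set of types of $W^k$ over $S\sm W$. If $W\subseteq W'$, there is a natural map $T_W\to T_{W'}$ of rank $\rho(W,W')$. Let $W^*$ be the largest member for which $T_W\to T_{W^*}$ is bijective. Number the elements of each set $T_{W^*}$ arbitrarily, and transport this numbering to $T_W$. If $T_W\to T_{W'}$ is bijective, then $W^*=(W')^*$. So the resulting tree, with sizes $\rho(W)$, satisfies (T1). It satisfies (T2) by Proposition \ref{linked}.

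Label each node $W$ with the map sending an element of $T_W$ to the $G$-orbit containing it. If $W$ has children $W_1,W_2$, add to this label the rule from Lemma \ref{basic} that computes the type of a tuple in $W^k$ from the positions and types of its two parts. In terms of our numberings, these labels come from a finite set, which we order by equality.

Let $\iota$ be an embedding of the tree of $S$ into the tree of $S'$. It maps leaves to leaves, so it induces a map $\iota:S\to S'$, which is strictly increasing from $<_S$ to $<_{S'}$. We claim that for $a\in W^k$, the type of $a$ has the same number in $T_W$ as the type of $\iota(a)$ has in $T_{\iota(W)}$. This is clear for leaves. For an inner node, apply induction to the two parts of $a$. The numbers of their images do not change on the paths up to the children of $\iota(W)$, and $W$ and $\iota(W)$ carry the same rule. This proves the claim. For $W=S$, it shows that $a$ and $\iota(a)$ lie in the same orbit for all $a\in S^k$. By Lemma \ref{arity}(1), the map $\iota$ is the restriction of an element of $G$.

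Choose an ultrafilter on the set of finite non-empty subsets of $X$ that contains $\{S\mid F\subseteq S\}$ for every finite $F$. Define $v<w$ if $v<_Sw$ for almost all $S$. This is a linear order, and every finite $F$ lies in some $S$ such that $<$ and $<_S$ agree on $F$. To a $Q$-labelled set $(F,\lambda)$ we assign the tree of such an $S$. We add $\lambda(v)$ to the label of each leaf $v\in F$, and we add a new symbol, incomparable with $Q$, to all other labels. By the previous paragraph, an embedding between two such trees implies $(F,\lambda)\sqsubseteq(F',\lambda')$. So $<$ is admissible by Lemma \ref{trees}.

(4) $\Rightarrow$ (3). This is the usual Gr\"obner argument, with supports recorded as in \cite{GLa}. Order the variables $x_{i,v}$ first by $v$ and then by $i$, and order the monomials lexicographically. For an invariant ideal $J$, a finite set $S$ and a monomial $u\in R_S$, let $C_J(S,u)\subseteq\KK$ be the ideal of coefficients of $u$ in those elements of $J\cap R_S$ that contain no larger monomial. Regard $(S,u)$ as a set labelled by exponent vectors in $\NN_0^c$, which form a wqo by Dickson's lemma. Then $(S,u)\sqsubseteq(S',u')$ implies $C_J(S,u)\subseteq C_J(S',u')$.

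Suppose that $J_1\subsetneq J_2\subsetneq\cdots$ are invariant ideals. Choose $S_n$ such that $R_{S_n}$ meets $J_{n+1}\sm J_n$, and let $u_n$ be the least leading monomial of an element of this intersection. By minimality, $C_{J_n}(S_n,u_n)\subsetneq C_{J_{n+1}}(S_n,u_n)$. Along a subsequence on which $(S_n,u_n)$ is ascending, the ideals $C_{J_n}(S_n,u_n)$ therefore increase strictly. This is impossible, as $\KK$ is Noetherian.
\end{proof}

\begin{remark}\label{rem}
The order in (4) cannot be chosen freely. Let $G$ be the group of increasing bijections of $\mathbb{Q}$. It satisfies (1) by Higman's lemma. There is a second linear order $<$ on $\mathbb{Q}$ such that every finite permutation occurs as the relative position of the two orders on some subset. For this order and a single label, $\sqsubseteq$ is pattern containment of permutations, which has infinite antichains.
\end{remark}

We turn to the consequences announced in the introduction. A relational structure is \emph{homogeneous} if every isomorphism between finite induced substructures extends to an automorphism.

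\begin{corollary}\label{pouzet}
Let $\mathbf{X}$ be a homogeneous relational structure whose finite substructures, coloured with two colours, are well-quasi-ordered by colour-preserving embeddings.
\begin{compactenum}[(1)]
\item For every wqo $Q$, the $Q$-labelled finite substructures of $\mathbf{X}$ are well-quasi-ordered by embeddings that weakly increase labels. This remains true after expanding $\mathbf{X}$ by a suitable linear order.
\item The number of isomorphism types of $n$-element substructures of $\mathbf{X}$ grows at most exponentially in $n$.
\end{compactenum}
\end{corollary}
\begin{proof}
Reading the two colours as the exponents $1$ and $2$, we see that the automorphism group of $\mathbf{X}$ satisfies Theorem \ref{main}(1). So the first statement follows from Theorem \ref{main}(4). In the proof of the theorem, the orbit of an $n$-element set is determined by a binary tree with $2n-1$ nodes, whose labels and edge maps come from a fixed finite set. There are at most exponentially many such trees.
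\end{proof}

Finally, let $\KK$ be a field and let $<$ be admissible. Call a term order on $R$ \emph{compatible} if, whenever $g\in G$ is increasing on a finite set $S$, it preserves the order of the monomials of $R_S$. The lexicographic order used above is an example. The following statement is the analogue of Lindner's result for the monoid of increasing maps on $\NN$, and its proof uses her selection argument \cite{Li}.

\begin{theorem}\label{initial}
Let $J\subseteq R$ be a $G$-invariant ideal. As $\preceq$ ranges over the compatible term orders, only finitely many families $(\iin_\preceq(J\cap R_S))_S$ occur. In particular, there are only finitely many ideals $\iin_\preceq(J)$.
\end{theorem}
\begin{proof}
The \emph{$n$-truncation} of a family is its restriction to the sets $S$ with $|S|\leq n$. Up to increasing maps induced by $G$, there are finitely many such sets, and each ideal $J\cap R_S$ has finitely many initial ideals \cite{MR}. So there are finitely many $n$-truncations.

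Suppose there are infinitely many families. Then we can successively choose an $n$-truncation for each $n$ that extends the previous one and is shared by infinitely many families. These truncations define a family $(L_S)_S$. Each $L_S$ is an initial ideal of $J\cap R_S$, and $g\cdot L_S\subseteq L_{S'}$ whenever $g$ is increasing on $S$ and $gS\subseteq S'$.

As $<$ is admissible, the pairs $(S,u)$ with $u$ a monomial in $L_S$ all lie above finitely many of them with respect to $\sqsubseteq$. Let $n$ bound $|S|$ for these finitely many pairs. Every compatible order with the chosen $n$-truncation then satisfies $L_S\subseteq\iin_\preceq(J\cap R_S)$ for all $S$. Equality must hold, since the monomials outside either ideal form a basis of $R_S/(J\cap R_S)$. Thus only one family has this truncation, contrary to its choice.

The last assertion follows because $\iin_\preceq(J)$ is generated by the ideals $\iin_\preceq(J\cap R_S)$.
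\end{proof}

\end{document}
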